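# Tensor valuations on lattice polytopes in all dimensions: Ehrhart coefficients and cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the $\mathrm{SL}_n(\mathbb Z)$-equivariant, translation covariant tensor valuations on lattice polytopes in every dimension and every rank, and we diagonalize the Hecke operators on them. For $n\ge4$ the Ehrhart tensor coefficients form a basis, so the Betke–Kneser theorem holds in all ranks. For $n=2,3$ there are further valuations, given by periods of elliptic cusp forms. Their Ehrhart–Hecke zeta functions are shifted $L$-functions of these cusp forms, multiplied by $\zeta(s-2)$ when $n=3$.

## 1. Introduction

Let $n\ge2$, and let $S=\bigoplus_rS^r=\mathbb R[e_1,\dots,e_n]$ be the symmetric algebra of $\mathbb R^n$. A map $Z$ on the polytopes with vertices in $\mathbb Z^n$ is a *valuation* if $Z(\emptyset)=0$ and $Z(P)+Z(Q)=Z(P\cup Q)+Z(P\cap Q)$ whenever all four sets are such polytopes.

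Let $\mathrm{Val}^r(n)$ be the space of $S^r$-valued valuations that satisfy $Z(gP)=gZ(P)$ for $g\in \mathrm{SL}_n(\mathbb Z)$ and are *translation covariant*. This means that
$$Z(P+v)=\sum_{j=0}^r Z^{(j)}(P)\,\frac{v^j}{j!}\qquad(v\in\mathbb Z^n)$$
for some $S^{r-j}$-valued maps $Z^{(j)}$. Let $\mathrm{Val}^r_i(n)$ be the subspace on which $Z(mP)=m^iZ(P)$ for all integers $m\geq 0$. **Throughout, $d=r-i$.**

The *Ehrhart tensors* $L^r_i\in\mathrm{Val}^r_i(n)$ are defined by
$$L^r(P)=\frac1{r!}\sum_{x\in P\cap\mathbb Z^n}x^r,\qquad L^r(mP)=\sum_{i=0}^{n+r}L^r_i(P)\,m^i .$$

For a lattice $\Lambda\supseteq\mathbb Z^n$, choose $g$ with $g\Lambda=\mathbb Z^n$ and $\det g>0$, and put $Z^\Lambda(P)=g^{-1}Z(gP)$. The *Hecke operators*
$$T(m)Z=\sum_{[\Lambda:\mathbb Z^n]=m}Z^\Lambda$$
act on each $\mathrm{Val}^r_i(n)$.

### Previous results

- Betke and Kneser [BK] proved that the Ehrhart coefficients $L^0_0,\dots,L^0_n$ form a basis of $\mathrm{Val}^0(n)$.
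- Gunnells and Rodriguez Villegas [GRV] showed that this is a Hecke eigenbasis. They compared its members with Eisenstein series and asked how large the space of eigenforms is. Alfes, Maglione and Voll [AMV] proved the symplectic analogue and studied the resulting zeta functions.
- Ludwig and Silverstein [LS], building on [BL] and using symbolic computation, proved that the Ehrhart tensors form a basis for $r\le8$. (For $n=2$ this requires $\mathrm{GL}_2(\mathbb Z)$-equivariance; see [FLR].) They found a further valuation for $n=2$, $r=9$, and did not expect their classification to persist for $r\ge9$.
- Freyer, Ludwig and Rubey [FLR] classified the $\mathrm{GL}_2(\mathbb Z)$-equivariant planar valuations of all ranks. Böröczky, Domokos, Freyer, Haberl and Li [BDFHL] described the power-series-valued ones by functional equations, and noted that their dimensions agree with dimensions of spaces of modular forms.

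To my knowledge, no classification was known for any $n\ge3$ and $r\ge9$.

### New results

**Theorem A.** *For all $n\ge4$ and $r\ge1$, the Ehrhart tensors $L^r_1,\dots,L^r_{n+r}$ form a basis of $\mathrm{Val}^r(n)$.*

For $n=2,3$ we need more valuations. Let $\mathcal S_k$ be the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$, and let $s_k=\dim_{\mathbb C}\mathcal S_k$. Orient polygons counterclockwise, and attach to an edge with direction $(a,c)$ the cusp $a/c$. For a vertex $v$, let $\gamma_v$ be the hyperbolic geodesic from the cusp of the outgoing edge to the cusp of the incoming edge. For $F\in\mathcal S_k$ and $e_\tau=\tau e_1+e_2$, put
$$A_{F,i}(P)=\sum_v\frac{v^i}{i!}\int_{\gamma_v}F(\tau)\,e_\tau^{k-2}\,d\tau,\qquad B_F(P)=\sum_v\int_{\gamma_v}F(\tau)\det(v,e_\tau)\,e_\tau^{k-3}\,d\tau .$$
Let $C^r_i$ be the real span of the $\operatorname{Re}A_{F,i}$ with $F\in\mathcal S_{d+2}$ and, if $i=1$, of the $\operatorname{Re}B_F$ with $F\in\mathcal S_{r+3}$.

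For even $d\ge2$ put $E^r_i(P)=\sum(b^i-a^i)u^d$, where the sum runs over the oriented edges $[a,b]$ and $u$ is the primitive direction of the edge. For other $d$ put $E^r_i=0$. All these maps are defined to be $0$ on points and segments.

For such a planar valuation $Y$ and a polytope $P\subset\mathbb R^3$, let $\delta Y(P)$ be the sum of $Y$ over the oriented facets of $P$ (see §4).

**Theorem B.** *Let $r,i\ge1$. Put $c^r_i=s_{d+2}$ for $i\ge2$, and $c^r_1=s_{r+1}+s_{r+3}$. Then*
$$\mathrm{Val}^r_i(2)=\mathbb RL^r_i\oplus\mathbb RE^r_i\oplus C^r_i,\qquad \mathrm{Val}^r_i(3)=\mathbb RL^r_i\oplus\delta C^r_i,$$
*and $\dim C^r_i=\dim\delta C^r_i=2c^r_i$. For $n\in\{2,3\}$ and $i\le n+r$, the $\mathrm{GL}_n(\mathbb Z)$-equivariant subspace has dimension $1+c^r_i$.*

For $n=2$ the last sentence recovers the dimension formula of [FLR].

Following [AMV], the *zeta function* of a Hecke eigenvector with eigenvalues $\lambda(m)$ is $\sum_m\lambda(m)m^{-s}$.

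**Theorem C.** *Every $\mathrm{Val}^r_i(n)$ has a Hecke eigenbasis drawn from the following table, in which $F$ runs over normalized eigenforms.*

| eigenvector | zeta function |
|---|---|
| $L^r_i$, and $E^r_i$ for $n=2$ | $\zeta(s+d)\prod_{j=1}^{n-1}\zeta(s-j)$ |
| $\operatorname{Re}A_{F,i}$, $\operatorname{Im}A_{F,i}$ | $L(F,s+d)$ |
| $\operatorname{Re}B_F$, $\operatorname{Im}B_F$ | $L(F,s+r)$ |
| $\delta Y$, with $Y$ from the previous two rows | $\zeta(s-2)$ times that of $Y$ |

*For $n=2g\ge4$, the Ehrhart tensors are also an eigenbasis for the symplectic operators $T^{\mathsf C}_{g,k,p}$ of [AMV], with eigenvalues $\Phi^{\mathsf C}_{g,k,\,i-r}(p)$.*

In particular, the spherical parameters of [AMV] with negative index $\ell$ also have an Ehrhart-theoretic meaning.

**Example.** Let
$$f(a,b,c)=(a-b)^2(b-c)^2(c-a)^2(a+b-2c)(b+c-2a)(c+a-2b).$$
Summing $f$ over the triangles $[a,b,c]$ of a unimodular triangulation gives a valuation of rank $9$. It is a multiple of $\operatorname{Im}B_\Delta$, where $\Delta=\sum\tau(m)q^m$ is Ramanujan's cusp form, so its eigenvalues are $\tau(m)/m^9$. For $m=2$ this says
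$$\sum_{\rm cyc}\big(f(2a,a+b,2c)+f(a+b,2b,2c)\big)=-24f(a,b,c).$$
At $(a,b,c)=(0,1,3)$ both sides equal $17280$.

**Method.** The main step (§5) concerns valuations on $\mathbb Z^3$ that vanish on polygons. In the hardest case we attach to such a valuation a modular symbol for $\mathrm{SL}_3(\mathbb Z)$ with poles. The poles vanish because certain $L$-values are nonzero. What remains is controlled by the Fourier series of a two-variable analogue of the Eichler integral. An algebraic argument (§6) then shows that the cusp forms do not extend to dimension four.

## 2. Preliminaries

We use the following standard facts; see [LS] for an account. Write $Z'=Z^{(1)}$.

- **(V1)** A valuation extends linearly to the span of the indicator functions of lattice polytopes [M3]. This span is generated by unimodular simplices [BK].
- **(V2)** $\mathrm{Val}^r(n)=\bigoplus_{i=0}^{n+r}\mathrm{Val}^r_i(n)$ [PK]. If $Z\in\mathrm{Val}^r_i(n)$, then $Z'\in\mathrm{Val}^{r-1}_{i-1}(n)$ and $Z^{(j+1)}=(Z^{(j)})'$. Moreover $(L^r_i)'=L^{r-1}_{i-1}$, and $L^r_{r+n}(P)=\frac1{r!}\int_Px^r\,dx$.
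- **(V3)** A translation invariant $i$-homogeneous valuation is zero if $i>n$. If $i=n$, it is volume times a fixed tensor [M1, M2].
- **(V4)** If $Z\in\mathrm{Val}^r_i(n)$, then $Z(\operatorname{relint}P)=(-1)^{\dim P+i}Z(-P)$ [M1, LS].

We say that $Z$ has *sign* $\epsilon=\pm1$ if $Z(gP)=\epsilon\,gZ(P)$ for all $g\in\mathrm{GL}_n(\mathbb Z)$ with $\det g=-1$. Each $\mathrm{Val}^r_i(n)$ is the direct sum of its two sign components.

We call $Z$ *simple* if it vanishes on polytopes of dimension $<n$. Simple valuations are additive on dissections. By (V4), a nonzero simple $Z\in\mathrm{Val}^r_i(n)$ of sign $\epsilon$ satisfies
$$\epsilon^n(-1)^{n+d}=1.\tag{1}$$
A simple $0$-homogeneous valuation is zero, so a simple $1$-homogeneous one is translation invariant.

**Lemma 2.1.** *Let $Z\in\mathrm{Val}^r(n)$ have sign $\epsilon$. There are unique forms $f_k(x_0,\dots,x_k)$ of degree $r$, for $0\le k\le n$, such that*
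$$Z([v_0,\dots,v_k])=f_k(v_0,\dots,v_k)$$
*for all unimodular simplices, positively oriented if $k=n$. If $\epsilon=1$, all $f_k$ are symmetric. If $\epsilon=-1$, then $Z$ is simple and $f_n$ is alternating. Conversely, a valuation given by such forms lies in $\mathrm{Val}^r(n)$ and has sign $\epsilon$.*

*Proof.* The polynomial $z_j=Z^{(j)}([0,e_1,\dots,e_k])$ is invariant under all shears fixing $e_1,\dots,e_k$. Hence it involves only these variables. Put
$$f_k=\sum_j z_j(x_1-x_0,\dots,x_k-x_0)\,x_0^j/j!.$$
A polynomial $G$ with $G(t,e_1,\dots,e_n)=0$ for all $t\in\mathbb Z^n$ is zero, because $S$ is a domain. This gives uniqueness and the symmetries. If $\epsilon=-1$ and $k<n$, the reflection $e_n\mapsto-e_n$ gives $z_j=0$. The converse follows from (V1) and Taylor's formula. ∎

By the same remark on $G$, every dissection identity used below is an identity of polynomials. For simple $Z$ we call $f=f_n$ *the polynomial of $Z$*; it determines $Z$. Since $f_0$ is a multiple of $x_0^r$, we have $\mathrm{Val}^r_0(n)=0$ for $r\ge1$. The lemma also shows that restriction maps $\mathrm{Val}^r_i(n)$ to $\mathrm{Val}^r_i(k)$ for $2\le k<n$.

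**Lemma 2.2.** *Let $n\ge3$ and let $Z$ be simple of sign $\epsilon$, with polynomial $f$. Every coefficient of $f$ with respect to one variable is the polynomial of a simple valuation of sign $\epsilon$ on $\mathbb Z^{n-1}$.*

*Proof.* Expand the valuation $Q\mapsto Z(\operatorname{conv}(Q\cup\{e_n\}))$ in powers of $e_n$ and apply Lemma 2.1. ∎

We also need the forms
$$\psi_j=(b^j-a^j)(b-a)^{r-j},\qquad 1\le j\le r+1.$$
They are eigenvectors of $\psi\mapsto\psi(2a,a+b)+\psi(a+b,2b)$ with eigenvalues $2^j$, so they form a basis of the binary forms of degree $r$. The form $\psi_j$ is alternating if $r-j$ is even and symmetric otherwise. This gives the following.

**Lemma 2.3.** *The forms $\psi(b,c)-\psi(a,c)+\psi(a,b)$, with $\psi$ alternating of degree $r$, are exactly the polynomials of the linear combinations of the $E^r_j$.*

## 3. The plane

### Period polynomials

Let $W_d$ be the space of $\rho\in(xy)^{-1}\mathbb R[x,y]$, homogeneous of degree $d$, such that
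$$\rho(y,-x)=-\rho(x,y),\qquad \rho(a,b)+\rho(b,c)+\rho(c,a)=0\quad\text{if }a+b+c=0.$$
Let $W_d^0$ be its subspace of polynomials, and let $W_d^\epsilon$ be the subspace where $\rho(y,x)=\epsilon\rho(x,y)$. Elements of $W_d^+$ are odd in each variable. Elements of $W_d^-$ are even in each variable, and hence are polynomials.

One checks directly that $W_{-2}=\mathbb R\,(xy)^{-1}$, and that $W_d=0$ if $d$ is odd, $d=0$ or $d<-2$.

Let $d\ge2$ be even. For $F\in\mathcal S_{d+2}$ put $\rho_F=\int_{i\infty}^0F(\tau)(\tau x+y)^d\,d\tau$. The Eichler–Shimura theorem (see [KZ, §1]) says that $F\mapsto\operatorname{Re}\rho_F$ is injective and that
$$W^0_d=\mathbb R(x^d-y^d)\oplus\{\operatorname{Re}\rho_F:F\in\mathcal S_{d+2}\}.$$

Let $\rho_d^{\rm Eis}$ be the part of degree $d$ of $\frac14\coth(x/2)\coth(y/2)$; compare [Za]. It lies in $W_d$ by the addition formula for $\coth$. The polar part of any element of $W_d$ is a multiple of $x^{d+1}/y+y^{d+1}/x$, so $W_d=W_d^0\oplus\mathbb R\rho^{\rm Eis}_d$. With $F$ running over normalized eigenforms, we obtain the bases
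$$\{\rho_d^{\rm Eis},\ \operatorname{Re}\rho_F\}\ \text{ of }W_d^+,\qquad\{x^d-y^d,\ \operatorname{Im}\rho_F\}\ \text{ of }W_d^-.\tag{2}$$

### Valuations from periods

By Manin's presentation of modular symbols (see [CP, Theorem B]), each $\rho\in W_d$ defines a unique function $\{\alpha,\beta\}_\rho$ of pairs of rational lines such that

- $\{\alpha,\beta\}_\rho+\{\beta,\gamma\}_\rho=\{\alpha,\gamma\}_\rho$, and
- $\{u,w\}_\rho=\rho(u,w)$ for every positive basis $u,w$ of $\mathbb Z^2$.

For a vertex $v$ of a polygon with successor $v_+$ and predecessor $v_-$, write $\{v\}_\rho=\{v_+-v,\,v_--v\}_\rho$. Let $\iota_v$ be the derivation of $S$ with $\iota_v(u)=\det(v,u)$ for $u\in\mathbb R^2$. For $\rho\in W_d$ and $\sigma\in W^0_{r+1}$ put
$$A_{\rho,i}(P)=\sum_v\frac{v^i}{i!}\{v\}_\rho,\qquad B_\sigma(P)=\sum_v\iota_v\{v\}_\sigma .$$
Such sums over vertex cones go back to Brion and Lawrence and are also used in [FLR].

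These maps are simple valuations. To see this, refine the normal fans of the polytopes concerned to a common fan, and write the sums as sums over its two-dimensional cones. If $P\cup Q$ is convex, the two vertices that a cone selects in $P$ and $Q$ are the two it selects in $P\cup Q$ and $P\cap Q$. For points and segments the sums telescope to $0$.

Since $\sum_v\{v\}_\rho=0$, the valuation $B_\sigma$ is translation invariant. For the same reason the poles cancel in
$$A_{\rho,i}([a,b,c])=\sum_{\rm cyc}\frac{a^i}{i!}\rho(b-a,c-a).\tag{3}$$
So $A_{\rho,i}\in\mathrm{Val}^{d+i}_i(2)$, $A_{\rho,i}'=A_{\rho,i-1}$, and $B_\sigma\in\mathrm{Val}^r_1(2)$. If $\rho,\sigma\in W^\epsilon$, then $A_{\rho,i}$ has sign $\epsilon$ and $B_\sigma$ has sign $-\epsilon$. The valuations of §1 are
$$A_{F,i}=A_{\rho_F,i},\qquad B_F=\frac{B_{\rho_F}}{k-2},\qquad E^r_i=-i!\,A_{x^d-y^d,\,i}.$$

**Proposition 3.1.** *Let $Z\in\mathrm{Val}^r_i(2)$ be simple.*

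1. *If $i\ge2$, then $Z=A_{\rho,i}$ for a unique $\rho\in W_d$.*
2. *If $i=1$, then $Z=A_{\rho,1}+B_\sigma$ with $\rho\in W_{r-1}$ and $\sigma\in W^0_{r+1}$. The pair is unique up to adding a multiple of $x^{r+1}-y^{r+1}$ to $\sigma$.*

*Proof.* (1) First let $i=2$, and put $Y=Z'$. Then $Y$ is translation invariant. It vanishes on every parallelogram $Q$, because $2Y(Q)=Y(2Q)=4Y(Q)$.

Hence the value of $Z$ on a parallelogram spanned by a positive basis $u,w$ does not depend on its position. Write this value as $uw\,\rho(u,w)$. Then $\rho(w,-u)=-\rho(u,w)$.

Let $\Sigma=[a,b,c]$ be a positive unimodular triangle. Dissecting $2\Sigma$ into $\Sigma+a$, $\Sigma+c$ and $[a,b]+[b,c]$ gives
$$2Z(\Sigma)=(a+c)Y(\Sigma)+(b-a)(c-b)\,\rho(b-a,c-b).$$
Multiplying by $a-c$ and summing cyclically gives the three-term relation, so $\rho\in W_d$. If $\rho=0$, then comparing two cyclic versions of the identity gives $Y=0$, and then $Z=0$. Since $A_{\rho,2}$ takes the value $uw\,\rho(u,w)$ on the parallelogram, the case $i=2$ follows.

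For $i>2$, induction gives $Z'=A_{\rho,i-1}$ for a unique $\rho$. Then $Z=A_{\rho,i}$ by (V3).

(2) By equation (1) we may assume that $r$ is odd. The polynomial of $Z$ is invariant under translations and cyclic permutations. Diagonalizing the cyclic permutation shows that such forms of degree $r$ span a space of dimension $2\lfloor(r+3)/6\rfloor$. This is $0$ for $r=1$, and it equals $2+2s_{r+1}+2s_{r+3}$ for $r\ge3$. In both cases it equals $\dim W_{r-1}+\dim W^0_{r+1}-1$. So it suffices to prove the uniqueness statement.

Put $R(x,y)=\partial_x\sigma-y\rho$. Using the two-term relation, one finds
$$(A_{\rho,1}+B_\sigma)([0,x,y])=R(y-x,-x)-R(y-x,-y),\qquad x=e_1,\ y=e_2 .$$
If this vanishes, then $R(a,b)=R(a,b-a)$, so $R$ is a multiple of $x^r$. After changing $\sigma$ by a multiple of $x^{r+1}-y^{r+1}$, we get $\partial_x\sigma=y\rho$. The two-term relation turns this into $\partial_y\sigma=-x\rho$. Euler's identity now gives $\sigma=0$, and hence $\rho=0$. ∎

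### Proof of Theorem B for $n=2$

Brion's formula for a unimodular simplex gives
$$L^r_i([v_0,\dots,v_k])=\sum_j\frac{v_j^i}{i!}\Big[\prod_{l\ne j}\frac1{1-e^{v_l-v_j}}\Big]_d,$$
where $[\ ]_d$ denotes the part of degree $d$. Since $1/(1-e^x)=\frac12-\frac12\coth(x/2)$, we obtain the following.

- For even $d\ge2$, $L^r_i=A_{\rho_d^{\rm Eis},i}$.
- For odd $d\ge-1$, $L^r_i([a,b])$ is a nonzero multiple of $\psi_i$.
- For $d=0$, $L^r_i(\{a\})=a^r/r!$.

Together with (V2) and Proposition 3.1, this shows that $L^r_i\ne0$ for $1\le i\le n+r$, in every dimension $n$.

Let $Z\in\mathrm{Val}^r_i(2)$ have sign $+1$. It vanishes on points unless $d=0$, and in that case we subtract a multiple of $L^r_i$ to make it do so. If $d$ is even, (V4) now shows that $Z$ vanishes on segments. If $d$ is odd, homogeneity gives
$$f_1(2a,a+b)+f_1(a+b,2b)=2^if_1(a,b).$$
So $f_1$ is a multiple of $\psi_i$, and we can again subtract a multiple of $L^r_i$.

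Valuations of sign $-1$ are simple. Thus $\mathrm{Val}^r_i(2)$ is spanned by $L^r_i$ and the simple valuations. Proposition 3.1 and (2) give the decomposition. They also show that each sign component of $C^r_i$ has dimension $c^r_i$. ∎

## 4. Facet sums and Hecke eigenvalues

Let $Y\in\mathrm{Val}^r_i(2)$ be simple of sign $\epsilon$. For a primitive covector $\eta$ on $\mathbb Z^3$, orient $\ker\eta$ as the boundary of $\{\eta\le0\}$. Transport $Y$ to this plane by an oriented lattice basis, and extend it to the parallel lattice planes by the covariance formula. Call the result $Y_\eta$, and put
$$\delta Y(P)=\sum_\eta Y_\eta(P^\eta),$$
where $P^\eta$ is the face of $P$ on which $\eta$ is maximal.

The map $P\mapsto1_{P^\eta}$ is a valuation. Hence $\delta Y\in\mathrm{Val}^r_i(3)$. It has sign $\epsilon$ and satisfies
$$(\delta Y)'=\delta(Y'),\qquad \delta Y|_{\mathbb Z^2}=(1+\epsilon)Y.$$
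If $\epsilon=-1$, the polynomial of $\delta Y$ is $Y_{123}-Y_{023}+Y_{013}-Y_{012}$. Here $Y_{abc}$ denotes the polynomial of $Y$ evaluated at $x_a,x_b,x_c$.

Put $D=\partial_{x_0}\partial_{x_1}\partial_{x_2}\partial_{x_3}$.

**Lemma 4.1.** *A valuation $Z\in\mathrm{Val}^r(3)$ of sign $-1$, with polynomial $f$, is of the form $\delta Y$ if and only if $Df=0$. On planar valuations of sign $-1$, the kernel of $\delta$ is spanned by the $E^r_j$.*

*Proof.* Necessity is clear. Suppose that $Df=0$. Let $Y$ be the valuation with polynomial $f(0,a,b,c)$, given by Lemma 2.2. The polynomial of $Z-\delta Y$ is alternating and vanishes at $x_0=0$, so it is divisible by $x_0x_1x_2x_3$. It is also killed by $D$, so it is zero.

If $\delta Y=0$, set $x_0=0$ and apply Lemma 2.3. The same lemma gives $\delta E^r_j=0$. ∎

We now compute the eigenvalues in Theorem C. That the listed eigenvectors span will follow from Theorems A and B.

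**Ehrhart tensors.** The $i$-homogeneous part of $\frac1{r!}\sum_{x\in P\cap j^{-1}\mathbb Z^n}x^r$ is $j^{-d}L^r_i$. By Möbius inversion, the points of exact order $j$ modulo $\mathbb Z^n$ contribute $a_jL^r_i$, where $\sum a_jj^{-s}=\zeta(s+d)/\zeta(s)$.

Such a point lies in $b_{m/j}$ superlattices of index $m$, where $b_m$ is the number of all superlattices of index $m$. Since $\sum b_mm^{-s}=\prod_{l=0}^{n-1}\zeta(s-l)$, this gives the stated zeta function.

The operator $T^{\mathsf C}_{g,k,p}$ sums $Z^\Lambda$ over an $\mathrm{Sp}_{2g}(\mathbb Z)$-stable set of lattices $\Lambda\subseteq p^{-2}\mathbb Z^n$. This group is transitive on the points of any given order in $\mathbb Q^n/\mathbb Z^n$. Hence $\sum_\Lambda1_\Lambda=\sum_{j=0}^2c_j1_{p^{-j}\mathbb Z^n}$ for some constants $c_j$, and $L^r_i$ has eigenvalue $\sum_jc_jp^{j\ell}$ with $\ell=i-r$. By [AMV, Theorem A] this equals $\Phi^{\mathsf C}_{g,k,\ell}(p)$ for $\ell=0,1,2$. Both expressions are polynomials of degree at most two in $p^\ell$, so they agree for all $\ell$.

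**Edge and facet sums.** Let $H$ be a rational hyperplane, and let $\Lambda_1\supseteq H\cap\mathbb Z^n$ be a lattice in $H$ of index $m_1$. Exactly $m_2^{n-1}$ superlattices of $\mathbb Z^n$ of index $m_1m_2$ meet $H$ in $\Lambda_1$. For $n=2$ this gives the eigenvalue $\sum_{m_1m_2=m}m_1^{-d}m_2$ on $E^r_i$. For $n=3$ it gives the factor $\zeta(s-2)$.

**Cusp forms.** Let $T(m)$ act on equivariant modular symbols by $\sum_g g^{-1}\{g\alpha,g\beta\}$, with $g$ as in §1. We have $g^{-1}e_{g\tau}=j(g,\tau)^{-1}e_\tau$ and $d(g\tau)=m\,j(g,\tau)^{-2}d\tau$, where $j$ is the usual automorphy factor. Hence
$$T(m)\rho_F=m^{2-k}\rho_{T_mF},$$
with $T_m$ the classical Hecke operator. Also $T(m)A_{\rho,i}=A_{T(m)\rho,i}$. Since $g^{-1}\iota_{gv}\,g=m\,\iota_v$, we have $T(m)B_\sigma=mB_{T(m)\sigma}$. This gives the two middle rows of the table.

**Lemma 4.2.** *Let $d\ge2$ be even, and let $U\subseteq W^\epsilon_d$ be a subspace stable under $T(p)$ for all primes $p$.*

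1. *If $\epsilon=1$ and the coefficient of $x^{d-1}y$ vanishes on $U$, then $U=0$.*
2. *If $\epsilon=-1$ and the coefficient of $x^{d-2}y^2$ vanishes on $U$, then $U\subseteq\mathbb R(x^d-y^d)$.*

*Proof.* The map $\rho\mapsto A_{\rho,2}$ is injective and commutes with $T(p)$. So the bases (2) consist of eigenvectors, with eigenvalues $p^{-d}(1+p^{d+1})$ and $p^{-d}a_p(F)$. Within each basis these eigenvalue systems are distinct. Hence $U$ is spanned by basis vectors.

The coefficient of $x^{d-1}y$ in $\rho^{\rm Eis}_d$ is nonzero. For an eigenform $F$ of weight $k=d+2\ge12$, the two coefficients in question are nonzero multiples of $L(F,k-2)$ and $L(F,k-3)$. Both points lie in the half-plane of absolute convergence of the Euler product, so both values are nonzero. ∎

## 5. Simple valuations in dimension three

**Theorem 5.1.** *Let $Z\in\mathrm{Val}^r(3)$ be simple of sign $\epsilon$, with polynomial $f$. If $\epsilon=1$, then $Z\in\mathbb RL^r_{r+3}$. If $\epsilon=-1$, then $Df=0$, so $Z=\delta Y$ for some $Y$.*

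We use induction on $r$. For $r=0$ the polynomial $f$ is constant and the claim is clear. Let $r\ge1$. We may assume that $Z$ is $i$-homogeneous with $i\geq1$.

### 5.1. The case $i\ge2$

If $\epsilon=1$, then $Z'\in\mathbb RL^{r-1}_{r+2}$ by induction. After subtracting a multiple of $L^r_{r+3}$ we have $Z'=0$, and we put $Y=0$. If $\epsilon=-1$, then $Z'=\delta Y$ with $Y$ homogeneous of degree $i-1$.

Suppose that $i\ge3$. Then $Y=A_{\rho,i-1}$ by Proposition 3.1, and $Z-\delta A_{\rho,i}$ is translation invariant. By (V3) it is volume times an $\mathrm{SL}_3(\mathbb Z)$-invariant element of $S^r$, so it is zero.

Now let $i=2$. For a positive basis $b-a,\ c-a,\ w$, put $\Pi(a,b,c;w)=Z([a,b,c]+[0,w])$. This is a polynomial, invariant under cyclic permutations of $a,b,c$. It is also invariant under translations of $a,b,c$, because $\delta Y$ vanishes on prisms: the top and bottom cancel, and the sides are parallelograms.

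Let $\Sigma=[x_0,\dots,x_3]$ be a positive unimodular simplex and $w=x_1-x_0$. The polytope $\Sigma+[0,w]$ dissects into $\Sigma$ and a prism, and also into $\Sigma+w$ and a prism. Comparing the two gives
$$\Pi(x_1,x_2,x_3;w)-\Pi(x_0,x_2,x_3;w)=w\,\delta Y(\Sigma).\tag{4}$$
Hadwiger's dissection $2\Sigma=\bigcup_j\big([x_0,\dots,x_j]+[x_j,\dots,x_3]\big)$ gives
$$2f=(x_0+x_3)\,\delta Y(\Sigma)+\Pi(x_1,x_2,x_3;x_1-x_0)+\Pi(x_0,x_1,x_2;x_3-x_2).\tag{5}$$

Let $\epsilon=1$. By (4), $\Pi$ is independent of $a$, and therefore also of $b$ and $c$. So $\Pi=\kappa w^r$ for a constant $\kappa$. Cutting the unit cube into two prisms in two different directions gives $\kappa e_1^r=\kappa e_3^r$. Hence $\kappa=0$, and $f=0$ by (5).

Let $\epsilon=-1$, and put $\Pi^*=\Pi-w\,Y(a,b,c)$. Then (4) reads
$$\Pi^*(a+w,b,c;w)-\Pi^*(a,b,c;w)=w\big(Y(a,a+w,c)-Y(a,a+w,b)\big).$$
So $\partial_b\partial_c\Pi^*$ is independent of $a$. By translation invariance it depends only on $c-b$ and $w$. Equation (5) becomes
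$$\begin{aligned}2f={}&(x_1+x_3)Y_{123}-(x_0+x_3)Y_{023}+(x_0+x_3)Y_{013}-(x_0+x_2)Y_{012}\\&+\Pi^*(x_1,x_2,x_3;x_1-x_0)+\Pi^*(x_2,x_0,x_1;x_3-x_2).\end{aligned}$$
Each of the first four terms omits a variable. Hence $Df$ depends only on $x_1-x_0$ and $x_3-x_2$, so it is killed by $\partial_{x_0}+\partial_{x_1}$. Being alternating, it is killed by $\partial_{x_j}+\partial_{x_l}$ for all $j\ne l$. It is therefore an alternating constant, so $Df=0$.

### 5.2. The case $i=1$: a modular symbol

Now $Z$ is translation invariant, and $\epsilon=(-1)^r$ by (1). By Lemma 2.2, $f(0,a,b,c)$ is the polynomial of a simple planar valuation. By (1) again, its homogeneous components have degrees $j\equiv r\pmod 2$.

If $r$ is odd, let $Y$ be the component of degree $1$, and replace $Z$ by $Z-\delta Y$. This does not change $Df$. By Lemma 2.3, it replaces the summand $Y$ of $f(0,a,b,c)$ by a combination of the $E^r_j$.

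For either parity, Proposition 3.1(1) and (3) now give
$$f(x_0,\dots,x_3)=\sum_{{\rm cyc}(1,2,3)}\mu(x_2-x_1,\,x_3-x_1;\,x_1-x_0),\qquad \mu(x,y;z)=\sum_{j\ge1}\rho_j(x,y)z^j,\tag{6}$$
with $\rho_j\in W^\epsilon_{r-j}$.

Regard elements of $S$ as functions on the dual space $V^*=(\mathbb R^3)^*$. A *frame* is a basis $\eta=(\eta_1,\eta_2,\eta_3)$ of the dual lattice. Its coordinate functions $u_1,u_2,u_3$ form a basis of $\mathbb Z^3$, and the frame is *positive* if $\det u=1$. Define a rational vector field on $V^*$ by
$$\Theta[\eta]=(\det u)^{r+1}\big(\mu(u_2,u_3;u_1)\,\eta_1+\mu(u_3,u_1;u_2)\,\eta_2+\mu(u_1,u_2;u_3)\,\eta_3\big).\tag{7}$$
We have
$$\mu(y,x;z)=\mu(x,y;-z)=-\mu(-x,y;z)=\epsilon\,\mu(x,y;z).$$
So $\Theta$ is alternating and is unchanged when any $\eta_j$ changes sign. It is also $\mathrm{SL}_3(\mathbb Z)$-equivariant.

Let $[v_0,\dots,v_3]$ be a positive unimodular simplex, and let $\eta_0,\dots,\eta_3$ be the linear parts of its barycentric coordinates. Put $\Theta_j=(-1)^j\Theta[\eta_0,\dots,\widehat{\eta_j},\dots,\eta_3]$. Then (6) says that
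$$f(v_0,\dots,v_3)=\sum_j\langle\Theta_j,v_0-v_j\rangle.$$
Since $f$ is invariant under even permutations, the same formula holds with any other vertex in place of $v_0$. Subtracting these formulas gives
$$\sum_j\Theta_j=0,\qquad f(v_0,\dots,v_3)=-\sum_j\langle\Theta_j,v_j\rangle.\tag{8}$$
The first identity applies to any four covectors with sum zero, three of which form a frame.

**Lemma 5.2.** *For every frame,*
$$\Theta[\alpha,\beta,\gamma]=\Theta[\alpha,\alpha+\beta,\gamma]+\Theta[\alpha+\beta,\beta,\gamma].$$

*Proof.* Let $J(\alpha,\beta;\gamma)$ be the left side minus the right side. Its $\gamma$-component vanishes, because each $\rho_j$ satisfies the period relations. Put
$$G(\alpha,\beta,\gamma)=J(\alpha,\beta;\gamma)-J(\alpha,\beta;\alpha+\gamma).$$
With $\beta'=\alpha+\beta$ and $\gamma'=\alpha+\gamma$, expansion gives
$$G(\alpha,\beta,\gamma)+G(\alpha,\gamma,\beta)=-\Theta[\beta,\gamma',\gamma]+\Theta[\beta',\gamma',\gamma]-\Theta[\beta',\beta,\gamma]+\Theta[\beta',\beta,\gamma'].$$
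This is zero by (8), applied to $\beta',-\beta,-\gamma',\gamma$. The first summand on the left lies in the span of $\alpha,\beta$, and the second in the span of $\alpha,\gamma$. So both are multiples of $\alpha$.

For positive frames with coordinates $x,y,z$, write $J=J_1(x,y,z)\alpha+J_2(x,y,z)\beta$. The rational functions $J_1,J_2$ do not depend on the frame. The frame $(\alpha,\beta,\alpha+\gamma)$ has coordinates $(x-z,y,z)$. Hence $J_2(x,y,z)=J_2(x-z,y,z)$, so $J_2=J_2(y,z)$ is independent of $x$.

Next, $J(\alpha,\beta;\gamma)=J(\alpha+\beta,-\alpha;\gamma)$, and the latter frame has coordinates $(y,y-x,z)$. Comparing components gives
$$J_1(x,y,z)=J_2(x,z),\qquad J_2(x,z)+J_2(y-x,z)=J_2(y,z).$$
Thus $J_2=\kappa yz^{r-1}$ for a constant $\kappa$. It follows that $G(\alpha,\beta,\gamma)=\kappa z^r\alpha$ and $G(\alpha,\gamma,\beta)=\pm\kappa y^r\alpha$. Their sum is zero and $r\ge1$, so $\kappa=0$. ∎

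The Steinberg module $\mathrm{St}$ of the rational dual space is the first homology group of its Tits building. It is generated by symbols $[\alpha,\beta,\gamma]$ of nonzero rational covectors. These are alternating, depend only on the three lines, and vanish on dependent triples. They satisfy (see [AR])
$$[\alpha,\beta,\gamma]=[\alpha,\beta,\xi]+[\beta,\gamma,\xi]+[\gamma,\alpha,\xi].\tag{9}$$

By Bykovskii's theorem ([By]; [CP, Theorem B]), $\mathrm{St}$ has a presentation whose generators are the frames. The relations are alternation, invariance under sign changes, and the relation of Lemma 5.2. So $\Theta$ extends to an equivariant homomorphism on $\mathrm{St}$.

### 5.3. The symbol has no poles

**Lemma 5.3.** *The function $\mu$ is a polynomial.*

*Proof.* This is clear for odd $r$, so let $r$ be even.

Consider equivariant homomorphisms $\Psi$ from $\mathrm{St}$ to the rational vector fields that are homogeneous of degree $r$. Call $\Psi$ *admissible* if $u_1u_2\langle\Psi[\eta],u_3\rangle$ is a polynomial for every rational basis $\eta$ with coordinates $u$. This condition does not refer to the lattice. So the admissible $\Psi$ form a space stable under the operators $T(p)\Psi=\sum_\Lambda\Psi^\Lambda$, where $\Psi^\Lambda$ is transported as in §1.

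For admissible $\Psi$, the relations in $\mathrm{St}$ show that $\Psi$ has the form (7) on frames, with some $\mu_\Psi\in\sum_{j\ge0}W^+_{r-j}z^j$ in place of $\mu$.

*Step 1: residues.* Let $\Psi$ be any homomorphism of this form, for instance $\Theta$. Put
$$R(a,b)=\big(z\,\mu_\Psi(a,z;b)\big)\big|_{z=0}=\sum_j\beta_j\,a^{r+1-j}b^j .$$
Frames generate $\mathrm{St}$. So all values of $\Psi$ have at most simple poles, along planes $w=0$ with $w\in\mathbb Z^3$ primitive. Put $\operatorname{res}_w\Psi=(w\Psi)|_{w=0}$.

On a frame, this residue is zero unless two of the $\eta_j$ lie in $w^\perp$. If $u_3=w$, it equals
$$(\det u)\big(R(u_2,u_1)\,\eta_1+R(u_1,u_2)\,\eta_2\big),$$
which does not depend on the choice of $\eta_3$.

Fix a lattice covector $\gamma$ with $\gamma(w)=1$. For $\alpha,\beta\in w^\perp$ put $\overline\Psi[\alpha,\beta]=\operatorname{res}_w\Psi[\alpha,\beta,\gamma]$. This is a modular symbol on the plane $w^\perp$, with values in vector fields tangent to that plane.

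Let $b_w:\mathrm{St}\to\mathrm{St}(w^\perp)$ be the homomorphism that retains the part of a cycle passing through the vertex $w^\perp$ of the building. It sends the symbol of a basis $\alpha,\beta,\gamma'$ with $\alpha,\beta\in w^\perp$ to $[\alpha,\beta]$. It kills the symbols of bases having fewer than two members in $w^\perp$. We have
$$\operatorname{res}_w\Psi=\overline\Psi\circ b_w,$$
because the two sides agree on frames.

So for any rational basis $\eta$, the field $\Psi[\eta]$ has poles only along the three coordinate planes, and its residues are tangent to these planes. Hence $\Psi$ is admissible. In particular, $\Theta$ is admissible.

*Step 2: two period polynomials.* Take $w=e_3$ and the standard frame. Then $X=\overline\Psi[\eta_1,\eta_2]$ has components $(R(y,x),R(x,y))$ at the point $\xi=(x,y)$. Put
$$\rho_\Psi=\operatorname{div}X,\qquad\sigma_\Psi=\det(\xi,X)=xR(x,y)-yR(y,x).$$
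Both operations commute with $\mathrm{SL}_2$. So $\rho_\Psi\in W^+_r$ and $\sigma_\Psi\in W^-_{r+2}$. Euler's identity gives
$$(r+2)R(x,y)=y\rho_\Psi+\partial_x\sigma_\Psi.\tag{10}$$

Exactly one superlattice of index $p$ contains $w/p$, and it contributes $p\overline\Psi$ to the residue of $T(p)\Psi$. The others project $p$-to-one onto the superlattices of index $p$ of $\mathbb Z^3/\mathbb Zw$. Hence $\overline{T(p)\Psi}=p\overline\Psi+p\,T(p)\overline\Psi$, and therefore
$$\rho_{T(p)\Psi}=p\rho_\Psi+p\,T(p)\rho_\Psi,\qquad\sigma_{T(p)\Psi}=p\sigma_\Psi+p^2\,T(p)\sigma_\Psi .$$
So, as $\Psi$ runs over the admissible homomorphisms, the $\rho_\Psi$ and the $\sigma_\Psi$ form Hecke-stable spaces.

*Step 3: two coefficients vanish.* We have $\beta_r=0$, because $W_0=0$. The $\alpha$-component of the three-term relation reads
$$\mu_\Psi(y,z;x)=\mu_\Psi(y,z;x-y)+\mu_\Psi(x-y,z;y)+\mu_\Psi(y-x,z;x).$$
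By symmetry in the first two arguments, the coefficient of $z^{r-1}$ in $\mu_\Psi(a,z;b)$ is $\kappa a+\beta_2b^2/a$ for a constant $\kappa$. Substituting this into the relation gives $3\beta_2x=0$, so $\beta_2=0$.

The coefficient of $x^{r-1}y$ in $\rho_\Psi$ is $2\beta_2+r\beta_r=0$. The coefficient of $x^ry^2$ in $\sigma_\Psi$ is $\beta_2-\beta_r=0$. By Lemma 4.2, $\rho_\Psi=0$ and $\sigma_\Psi\in\mathbb R(x^{r+2}-y^{r+2})$. By (10), $R=\beta_0x^{r+1}$.

For $\Psi=\Theta$ we have $\beta_0=0$, because the sum in (6) starts at $j=1$. So $R=0$, and $\mu$ has no poles. ∎

If $r\le7$, the proof of Theorem 5.1 is now complete. There are no cusp forms of weight at most $8$, so each $\rho_j$ is a multiple of $x^{r-j}-y^{r-j}$. For even $r$ this forces $\mu=0$. For odd $r$, (6) writes $f$ as a sum of terms that each omit a variable.

### 5.4. A two-variable Eichler integral

Let $r\ge8$. All values of $\Theta$ are now polynomial vector fields of degree $r$. For nonzero rational covectors put
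$$\Phi(\alpha,\beta;\xi)=\Theta[\alpha,\beta,\xi](\xi)\in V^*.$$
This imitates the passage from period polynomials to Eichler integrals, or to Dedekind symbols [Fu]. By (9),
$$\Theta[\alpha,\beta,\gamma](\xi)=\Phi(\alpha,\beta;\xi)+\Phi(\beta,\gamma;\xi)+\Phi(\gamma,\alpha;\xi).\tag{11}$$

By equivariance and homogeneity, there are functions $\phi_1,\phi_2,\phi$ on $\mathbb Q^2$ with the following property. For every positive frame $(\alpha,\beta,\gamma)$ and every rational $\xi=x\alpha+y\beta+z\gamma$ with $z\ne0$,
$$\Phi(\alpha,\beta;\xi)=z^r\phi_1\,\alpha+z^r\phi_2\,\beta+z^{r-1}\phi\,\xi,\tag{12}$$
where the three functions are evaluated at $(x/z,y/z)$. For $z=0$ the left side is $0$. Replacing $\gamma$ by $\gamma+\alpha$ or $\gamma+\beta$ shows that the three functions are $\mathbb Z^2$-periodic.

In Steps 1–4, $(\eta_1,\eta_2,\eta_3)$ is the standard frame and $\xi=(s,t,1)$. Thus $\phi(s,t)$ is the third coordinate of $\Phi(\eta_1,\eta_2;\xi)$. Norms are maximum norms, and implied constants depend only on $\Theta$.

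*Step 1: the three functions are bounded.* Let $M_N$ be the maximum of their absolute values at points with a common denominator at most $N$. By periodicity it is finite and is attained at a point with $|s|,|t|\le\frac12$.

The points $(t/s,1/s)$ and $(1/t,s/t)$, when defined, also have a common denominator at most $N$. By (12), both $\Phi(\eta_2,\eta_3;\xi)$ and $\Phi(\eta_3,\eta_1;\xi)$ have norm at most $3\cdot2^{-r}M_N$. By (11),
$$\|\Phi(\eta_1,\eta_2;\xi)\|\le O(1)+6\cdot2^{-r}M_N.$$
Each of $|\phi|,|\phi_1|,|\phi_2|$ at $(s,t)$ is at most $\frac32$ times this norm. So $M_N\le O(1)+9\cdot2^{-r}M_N$, which gives $M_N=O(1)$.

*Step 2: smoothness.* We claim that for rational $0<h\le1$, the differences of $\phi$ of order $r+1$ with step $h$, in either variable, are $O(h^{5/2})$.

Let $(s_0,t_0)\in[0,1]^2$ be rational, and put $Q=h^{-1/2}$. By Dirichlet's theorem there are reduced fractions $a/q$ and $b/q'$ with $q,q'\le Q$ and
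$$|qs_0-a|\le1/Q,\qquad|q't_0-b|\le1/Q.$$
Put $\gamma=(a/q,b/q',1)$. Let $(s,t)$ be a rational point within distance $(r+1)h$ of $(s_0,t_0)$. Then $qs-a=O(1/Q)$.

The lattice in the plane spanned by $\eta_2$ and $\gamma$ has basis $\eta_2$ and $\zeta=(a,0,q)$, and $q\gamma=\zeta+(qb/q')\eta_2$. The continued fraction convergents $p_j/q_j$ of $qb/q'$ give covectors $q_j\zeta+p_j\eta_2$. They form a chain from $\eta_2$ to a multiple of $\gamma$. The chain has $O(Q)$ members, each of norm $O(Q^2)$.

Any two consecutive members extend to a positive frame in which the third coordinate of $\xi$ is $\pm(qs-a)$. By (12) and Step 1, each consecutive pair contributes $O(Q^{2-r})$ to $\Phi$. By (11), $\Phi$ is additive along a chain of coplanar covectors. Hence
$$\Phi(\eta_2,\gamma;\xi)=O(Q^{3-r})=O(h^{5/2}).$$
The same bound holds for $\Phi(\gamma,\eta_1;\xi)$.

By (11), $\phi(s,t)$ therefore differs by $O(h^{5/2})$ from the third coordinate of $\Theta[\eta_1,\eta_2,\gamma](s,t,1)$. The latter is a polynomial of degree at most $r$, so its differences of order $r+1$ vanish. This proves the claim.

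*Step 3: Fourier expansion.* Let $c_N(\mathbf m)$ be the normalized discrete Fourier coefficients of $\phi$ on $(\frac1N\mathbb Z/\mathbb Z)^2$, indexed by representatives with $\|\mathbf m\|\le N/2$.

For $m=\|\mathbf m\|\ge1$, take $h=\lfloor N/(2m)\rfloor/N$. Then $\frac14<mh\le\frac12$, so $|e^{2\pi\sqrt{-1}\,mh}-1|\ge\sqrt2$. Step 2 gives $c_N(\mathbf m)=O(m^{-5/2})$, uniformly in $N$.

Pass to a subsequence of $N=1!,2!,3!,\dots$ along which every coefficient converges. Since $\sum_{\mathbf m\ne0}\|\mathbf m\|^{-5/2}<\infty$, dominated convergence gives
$$\phi(s,t)=\sum_{k,l\in\mathbb Z}c(k,l)\,e^{2\pi\sqrt{-1}(ks+lt)}\quad\text{on }\mathbb Q^2,\qquad\sum_{k,l}|c(k,l)|<\infty .$$

*Step 4: the coefficients off the axes vanish.* Apply (11) to the coplanar covectors $\eta_1,\eta_1+\eta_2,\eta_2$. This gives $\phi(s,t)=\phi(s-t,t)+\phi(s,t-s)$, that is,
$$c(k,l)=c(k,k+l)+c(k+l,l).$$
Let $k,l>0$. Iterating $j$ times writes $c(k,l)$ as a sum over $2^j$ distinct pairs, each with coordinate sum greater than $j$. So $|c(k,l)|$ is bounded by every tail of a convergent series, and $c(k,l)=0$.

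The frame $(\eta_2,-\eta_1,\eta_3)$ gives $\phi(t,-s)=-\phi(s,t)$. Hence $c(k,l)=0$ whenever $kl\ne0$. This means that
$$\phi(s,t)=\chi_1(s)+\chi_2(t)$$
for some functions $\chi_1,\chi_2$.

The frame $(\eta_1,-\eta_2,-\eta_3)$ gives $\phi(s,t)=(-1)^{r-1}\phi(-s,t)$. So for even $r$ the function $\phi$ is odd in each variable, which forces $\phi=0$.

*Step 5: conclusion.* Insert (11) into (8), and put $x_j=\xi(v_j)$. For $\{a,b,k,l\}=\{0,1,2,3\}$, the term $\Phi(\eta_k,\eta_l;\xi)$ occurs in $\Theta_a$ and in $\Theta_b$ with opposite signs. Both $\eta_k$ and $\eta_l$ vanish on $v_b-v_a$. So (12) gives
$$f(x_0,\dots,x_3)=\sum_{a<b}\pm(x_b-x_a)^r\,\phi\Big(\frac{x_k-x_a}{x_b-x_a},\frac{x_l-x_a}{x_b-x_a}\Big)$$
for all pairwise distinct rational $x_j$. The signs and the order of $k,l$ depend only on $a,b$.

For even $r$ we conclude that $f=0$. For odd $r$, the right side is a sum of functions that each omit a variable. So the mixed difference of $f$ in all four variables vanishes on a Zariski dense set of rational boxes. Hence $Df=0$. This proves Theorem 5.1. ∎

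**Corollary 5.4.** *For $n\ge4$, every simple valuation in $\mathrm{Val}^r(n)$ is a multiple of $L^r_{r+n}$. In particular, there is no nonzero valuation of sign $-1$.*

*Proof.* The polynomial of $L^r_{r+n}$ is a multiple of the complete symmetric polynomial $h_r$. Let $Z$ be simple of sign $\epsilon$, with polynomial $f$. By Lemma 2.2, Theorem 5.1 applies to every coefficient of $f$ with respect to any $n-3$ of the variables.

If $\epsilon=1$, the coefficient of a monomial in $f$ is therefore unchanged when degree is moved from one variable to another. So $f\in\mathbb Rh_r$.

If $\epsilon=-1$, no monomial of $f$ involves four or more variables. But the exponents in a monomial of an alternating polynomial are distinct, so at least $n\ge4$ of them are positive. Hence $f=0$. ∎

### Proof of Theorem B for $n=3$

Let $Z\in\mathrm{Val}^r_i(3)$ have sign $+1$. Its restriction to $\mathbb Z^2$ is $cL^r_i+Y$, with $Y\in C^r_i$ of sign $+1$. Then $Z-cL^r_i-\frac12\delta Y$ is simple. By Theorem 5.1 it is zero unless $i=r+3$, in which case it is a multiple of $L^r_i$. Restriction to the plane also shows that the sum is direct and that $\delta$ is injective in sign $+1$.

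For sign $-1$, Theorem 5.1 and Lemma 4.1 show that $\delta$ maps the planar valuations onto those on $\mathbb Z^3$, with kernel $\mathbb RE^r_i$. ∎

## 6. Dimension four and higher

**Proposition 6.1.** *Let $r\geq1$. The restriction of any $Z\in\mathrm{Val}^r_i(4)$ to $\mathbb Z^2$ is a multiple of $L^r_i$.*

We first encode valuations of sign $+1$ by linear functionals. For a unimodular simplex $\Sigma$ of dimension $k$, put
$$\langle\Sigma\rangle=\sum_{\Sigma'}(-\tfrac12)^{k-\dim\Sigma'}1_{\Sigma'}=\sum_{\Sigma'}(\tfrac12)^{k-\dim\Sigma'}1_{\operatorname{relint}\Sigma'},$$
where the sums run over the nonempty faces of $\Sigma$.

In $\mathbb R[X_0,X_1,\dots]$, say that $X_{a_0}\cdots X_{a_k}$ has *length* $k+1$ and *weight* $\sum a_j$. Let $Z\in\mathrm{Val}^r(n)$ have sign $+1$. By Lemma 2.1 there is a unique linear functional $\ell_Z$, defined on the monomials of weight $r$ and length $1,\dots,n+1$, such that
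$$2^{k+1}Z\langle[v_0,\dots,v_k]\rangle=\sum_{a_0+\dots+a_k=r}\ell_Z(X_{a_0}\cdots X_{a_k})\prod_j\frac{v_j^{a_j}}{a_j!}$$
for all unimodular simplices. The functional $\ell_Z$ determines $Z$.

If $Z$ is $i$-homogeneous, (V4) gives $Z\langle\Sigma\rangle=(-1)^{k+d}Z\langle\Sigma\rangle$. Therefore
$$\ell_Z\text{ vanishes on all monomials of length}\equiv d\pmod 2.\tag{13}$$

Define polynomials $p_a$ by
$$\frac{1+qe^x}{1-qe^x}=\sum_ap_a(\theta)\frac{x^a}{a!},\qquad\theta=\frac{1+q}{1-q}.$$
Then $p_0=\theta$ and $p_{a+1}=\frac12(\theta^2-1)p_a'$. So $p_a$ has degree $a+1$ and the parity of $a+1$, and it is divisible by $\theta^2-1$ for $a\ge1$. Setting $q=-1$ gives the series $-\tanh(x/2)$, so $p_a(0)\ne0$ for odd $a$.

Let $\pi$ be the ring homomorphism with $\pi(X_a)=p_a$.

**Lemma 6.2.** *Let $w\ge1$.*

1. *The functionals of the linear combinations of the $L^w_j$ are exactly those of the form $\lambda\circ\pi$, with $\lambda$ a linear functional on $\mathbb R[\theta]$.*
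2. *Let $U_w$ be the space of polynomials of degree at most $w+3$ that have the parity of $w+1$ and are divisible by $\theta^2-1$. Then $\pi$ maps the span of the monomials of weight $w$ and length $1$ or $3$ onto $U_w$.*

*Proof.* (1) Summing over the lattice points of the cone over $\Sigma=[v_0,\dots,v_k]$ gives
$$2^{k+1}\sum_{m\ge1}q^m\sum_{x\in\mathbb Z^n}\langle\Sigma\rangle(x/m)\,e^x=\prod_j\frac{1+qe^{v_j}}{1-qe^{v_j}}-1 .$$
So the functional of $P\mapsto L^w(mP)$ is $\pi$ followed by taking the coefficient of $q^m$. For $m\ge1$ these valuations have the same span as the $L^w_j$. Images under $\pi$ of elements of positive weight vanish at $q=0$. Hence these coefficient functionals span the dual of any finite-dimensional space of such images.

(2) The image lies in $U_w$, which has dimension $\lfloor(w+3)/2\rfloor$. This is also the number of planar valuations $L^w_j$ with $1\le j\le w+2$ and $w-j$ even. These valuations are linearly independent. By (13) and part (1), their functionals are supported in lengths $1$ and $3$ and factor through $\pi$. So the image has at least this dimension. ∎

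*Proof of Proposition 6.1.* By Corollary 5.4, $Z$ has sign $+1$. By Theorem B we may assume that $i\ge1$ and that $d\ge2$ is even. Then $r\ge3$, and $Z$ vanishes on points.

Let $\mathcal M$ be the span of the monomials of weight $r$ and length $3$ or $5$. Let $\mathcal K\subseteq\mathcal M$ be the span of the products $X_kG$, where $G$ is a combination of monomials of weight $r-k$ and length $2$ or $4$, and $\pi(G)=0$.

*Step 1: $\ell_Z$ vanishes on $\mathcal K$.* For $k=r$, the condition $\pi(G)=0$ forces $G=0$. For $k<r$, let $Z_k(Q)$ be $k!$ times the coefficient of $e_4^k$ in
$$2Z(\operatorname{conv}(Q\cup\{e_4\}))-Z(Q),\qquad Q\subset\mathbb R^3 .$$
By Lemma 2.1, $Z_k\in\mathrm{Val}^{r-k}(3)$. Since $Z$ vanishes on points, $\ell_{Z_k}(G)=\ell_Z(X_kG)$.

By (13) for $Z$, the functional $\ell_{Z_k}$ vanishes in odd length. By (13) for the components of $Z_k$, it follows that $Z_k$ has only components of degree $j$ with $r-k-j$ odd. By Theorem B for $n=3$, these components are multiples of Ehrhart tensors. Lemma 6.2(1) now gives $\ell_Z(X_kG)=0$ whenever $\pi(G)=0$.

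*Step 2: $\mathcal K$ is the kernel of $\pi$ on $\mathcal M$.* Let $\mathcal M_0\subseteq\mathcal M$ be the span of the monomials divisible by $X_0$. Let $G$ be a monomial of length $2$ or $4$ and weight $w=r-k\ge2$.

If $w$ is odd, then $\pi(G)\in\theta U_w$. If $w$ is even, the same holds after subtracting a multiple of $p_1p_{w-1}$, since this product is nonzero at $\theta=0$. By Lemma 6.2(2),
$$X_kG\in\begin{cases}\mathcal K+\mathcal M_0&\text{if $w$ is odd},\\ \mathcal K+\mathcal M_0+\mathbb R\,X_kX_1X_{w-1}&\text{if $w$ is even}.\end{cases}$$

This rule applies to every monomial of $\mathcal M$, with $k$ its smallest index. Apply it once more to $X_1\cdot(X_kX_{w-1})$. We get $\mathcal M=\mathcal K+\mathcal M_0$ for even $r$, and $\mathcal M=\mathcal K+\mathcal M_0+\mathbb RX_1^2X_{r-2}$ for odd $r$.

Modulo $\mathcal K$, an element of the kernel of $\pi$ is therefore $X_0H+\kappa X_1^2X_{r-2}$, with $\kappa=0$ if $r$ is even. If $r$ is odd, evaluating at $\theta=0$ gives $\kappa=0$ as well. Then $\pi(H)=0$, so $X_0H\in\mathcal K$.

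*Step 3: conclusion.* By Steps 1 and 2, $\ell_Z=\lambda\circ\pi$ on $\mathcal M$ for some $\lambda$. By Lemma 6.2(1) and (13), there is a combination $Z^*$ of the $L^r_j$ with $r-j$ even such that $\ell_{Z^*}=\ell_Z$ in length $3$. So $Z-Z^*$ vanishes on $\langle\Sigma\rangle$ for all unimodular triangles and, by (13), for all unimodular segments. On points it equals $\kappa v^r$ for a constant $\kappa$.

For a unit square with diagonals $[a,a']$ and $[b,b']$,
$$\langle[a,a',b]\rangle+\langle[a,a',b']\rangle-\langle[a,b,b']\rangle-\langle[a',b,b']\rangle=\tfrac14(1_a+1_{a'}-1_b-1_{b'}).$$
Hence $\kappa(a^r+a'^r-b^r-b'^r)=0$, so $\kappa=0$. Thus $Z=Z^*$ on $\mathbb Z^2$, and the claim follows by homogeneity. ∎

**Proof of Theorems A and C.** Let $Z\in\mathrm{Val}^r(n)$ with $n\ge4$. By Corollary 5.4 it has sign $+1$. Apply Proposition 6.1 to the components of its restriction to $\mathbb Z^4$. After subtracting Ehrhart tensors, we may assume that $Z$ vanishes on $\mathbb Z^2$.

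Suppose that $Z$ vanishes on $\mathbb Z^{k-1}$, where $3\le k\le n$. Then its restriction to $\mathbb Z^k$ is simple. By Theorem 5.1 or Corollary 5.4, this restriction is a multiple of $L^r_{r+k}$, which we subtract. By induction on $k$, the Ehrhart tensors span $\mathrm{Val}^r(n)$. They are nonzero by §3 and have distinct degrees, so they form a basis. This proves Theorem A.

Theorem C follows from Theorems A and B, the Betke–Kneser theorem for $r=0$, and the eigenvalues computed in §4. ∎
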